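\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}

\title{The Critical Ising Backbone on $\Z^3$ Has Dimension Greater Than 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the high-temperature or random current expansion of the Ising two-point function, the two sources are joined by a path called the \emph{backbone}. We show that for the critical model on $\Z^3$, the backbone from $0$ to $x$ has more than $|x|^{1+\eps}$ steps with high probability. Here $x$ is sampled from the two-point function in a large box. Along a sequence of boxes, the exponent can be any number below $6/5$. (The predicted value is about $1.73$.) The proof joins pairs of short backbones in two different ways, and uses Jones's Traveling Salesman Theorem to recognize the joint afterwards.
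\end{abstract}

\section{Introduction}

Consider the nearest-neighbor Ising model on $\Z^3$ at its critical inverse temperature $\beta_c$, and let $G(x)=\langle\sigma_0\sigma_x\rangle$. The high-temperature expansion expresses $G(x)$ as a weighted count of edge sets $F$ in which $0$ and $x$ are the only vertices of odd degree. Start at $0$, repeatedly cross the first unused edge of $F$ in a fixed ordering of the six directions, and stop at $x$. The resulting path $\Gamma$ is the \emph{backbone} of Aizenman (1982). Its number of steps $|\Gamma|$ is expected to grow like $|x|^D$, where $D$ is the fractal dimension of the high-temperature graphs. Winter, Janke and Schakel (2008) found $D=1.7349(65)$ by simulation, and Shimada and Hikami (2016) obtained $1.7346(5)$ from the conformal bootstrap.

The analogous planar curve converges to $\mathrm{SLE}_3$ (Chelkak et al.\ 2014), which has dimension $11/8$ (Beffara 2008). In three dimensions it has been open, to our knowledge, whether $D>1$. The closest result is the inequality of Aizenman and Graham (1983). Read as a relation between exponents, it gives the mean length an exponent of at least $1+\eta$, where $G(x)\approx|x|^{-1-\eta}$. The infrared bound yields only $\eta\ge0$. We prove that the length exponent exceeds 1 without any assumption on $\eta$.

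Let $\Lambda_N=[-N,N]^3\cap\Z^3$ and $\chi(N)=\sum_{x\in\Lambda_N}G(x)$. Under $\P_N$, choose $X\in\Lambda_N$ with probability $G(X)/\chi(N)$, and let $\Gamma$ be the backbone from $0$ to $X$ in infinite volume. Precise definitions are in Section~\ref{sec:weights}.

\begin{thm}\label{main}
There are constants $\eps>0$ and $C<\infty$ such that for every $N\ge1$,
\[
\P_N\big(|\Gamma|\le|X|^{1+\eps}\big)\le CN^{-1/210}.
\]
\end{thm}

\noindent\emph{Remarks:} The odd part of a random current has the same law as $F$, so the theorem applies equally to random currents. It also bounds from below the size of the component of $F$ containing the sources, which does not depend on the ordering. If $\eta$ exists, then the uniform law on $\Lambda_N$ has density at most $N^{o(1)}$ with respect to the law of $X$. In that case $X$ may be taken uniform, with a factor $N^{o(1)}$ in the bound.

\medskip
Our $\eps$ is very small. A much larger exponent holds along a sequence of scales.

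\begin{thm}\label{explicit}
For every $a<6/5$ there is a $c>0$ such that $\P_N(|\Gamma|\le N^a)\le N^{-c}$ for infinitely many $N$. In particular, if $\log|\Gamma|/\log N$ converges in probability to a constant $D$, then $D\ge6/5$.
\end{thm}

Aizenman and Burchard (1999) proved that random curves have dimension greater than 1 when thin cylinders are unlikely to be crossed, nearly independently of one another. We use no crossing estimates. Instead we argue that if short backbones were common, joining them in pairs would produce more weight than the two-point function allows. Arguments of this type are familiar for self-avoiding walk: Madras (1995) joined polygons, and Duminil-Copin and Hammond (2013) rotated parts of a ballistic walk.

Two joining procedures are needed because the size of $\chi(n)$ is not known. Let $S$ be the total weight of the backbones that travel a distance of order $n$ in about $n$ steps. Joining two of them at a common endpoint gives, up to small powers of $n$,
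\[
(S/\chi(n))^2\lesssim n^{5/3}/\chi(n).
\]
This is useful when $\chi(n)$ is large. A short backbone also has many points near which it is almost straight at most scales. Joining it to a rotated backbone at such points creates a corner that can be located afterwards, and this gives
\[
(S/\chi(n))^2\lesssim \chi(n)/n^{1.73}.
\]
Since $1.73>5/3$, the product of the two bounds decays polynomially whatever $\chi(n)$ may be.

Section~\ref{sec:weights} collects the correlation inequalities we need and proves three lemmas on backbone weights. Section~\ref{sec:end} proves the first bound and Theorem~\ref{explicit}. Section~\ref{sec:flat} is deterministic and finds the straight points. Section~\ref{sec:corner} proves the second bound, and Section~\ref{sec:proof} combines the two. Section~\ref{sec:remarks} lists what remains open.

\section{Backbones and their weights}\label{sec:weights}

\noindent\textbf{Notation:} We write $|x|$ for the Euclidean norm and $B(x,s)$ for a closed ball. The letters $c,C$ denote positive absolute constants. Put $t=\tanh\beta_c$, and let $\partial F$ be the set of odd-degree vertices of an edge set $F$. For a finite subgraph $H$ of $\Z^3$, let
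\[
Z_H(A)=\sum_{F\subset H,\ \partial F=A}t^{|F|},\qquad
G_H(a,b)=\frac{Z_H(\{a\}\triangle\{b\})}{Z_H(\emptyset)}=\langle\sigma_a\sigma_b\rangle_H .
\]
For infinite $H$, define $G_H$ as the increasing limit over finite subgraphs. Deleting an edge set $E$ from $H$ gives the graph $H\setminus E$. We abbreviate $G^E=G_{\Z^3\setminus E}$.

\medskip
We use five standard facts.
\begin{enumerate}
\item (Griffiths 1967.) $G_H$ is increasing in $H$, and $G_H(a,b)\ge G_H(a,z)G_H(z,b)$. If $zy$ is an edge of $H$, then $G_H(z,y)\ge t$.
\item (Lebowitz 1974.) $\langle\sigma_a\sigma_b\sigma_y\sigma_z\rangle_H\le G_H(a,b)G_H(y,z)+G_H(a,y)G_H(b,z)+G_H(a,z)G_H(b,y)$.
\item (Infrared bound; Fr\"ohlich, Simon and Spencer 1976. See Duminil-Copin and Panis (2025) for this form.) $G(x)\le C/(1+|x|)$.
\item (Simon 1980, Lieb 1980.) $\sum_{\|x\|_\infty=r}G_{\Lambda_r}(0,x)\ge c$ for every $r\ge1$.
\item (Messager and Miracle-Sol\'e 1977.) If $x,y\in\Lambda_r$ and $\|y\|_1\le\|x\|_\infty$, then $G_{\Lambda_r}(0,y)\ge G_{\Lambda_r}(0,x)$.
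\end{enumerate}
Property 5 is usually stated in infinite volume, but the same proof works in a box. Let $\theta$ be reflection in a plane $\{x_i=k\}$ with $2k\in\Z$, or $\{x_i-x_j=k\}$ with $k\in\Z$, where $k\ge0$. It maps the part of $\Lambda_r$ beyond the plane into $\Lambda_r$. Take as variables $\sigma_y\pm\sigma_{\theta y}$ for $y$ on the near side and $\sigma_y$ for $y$ in the plane, treating spins outside $\Lambda_r$ as free. The exponent of the Gibbs weight is then a constant plus a polynomial with nonnegative coefficients, and each monomial has nonnegative sum over the spins. Hence $G_{\Lambda_r}(0,y)\ge G_{\Lambda_r}(0,\theta y)$ for $y$ on the near side. By symmetry, assume that $x$ and $y$ have nonnegative coordinates, the first being largest. Reflections of the first kind lead from $x$ to $(\|y\|_1,0,0)$, and those of the second kind lead from there to $y$.

Properties 4 and 5 give
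\begin{equation}\label{connector}
G_{\Lambda_r}(0,y)\ge c\,r^{-2}\qquad\text{for }\|y\|_1\le r.
\end{equation}
There are at least $r^3$ such points $y$. Using also Property 3, and Property 5 in the limit $r\to\infty$, we obtain for $m\ge n\ge1$
\begin{equation}\label{chi}
cn\le\chi(n)\le Cn^2,\qquad
G(x)\le\frac{C\chi(n)}{n^3}\ \text{ if }\|x\|_\infty\ge n,\qquad
\chi(m)\le C\Big(\frac mn\Big)^3\chi(n).
\end{equation}

\medskip
\noindent\textbf{Definitions:} Fix an ordering of the six directions. An edge set $F$ is explored from a vertex $a$ in stages. At each stage we examine the first unexamined edge at the current vertex, and cross it if it belongs to $F$. A \textbf{trail} $\alpha$ is the record of finitely many stages of such an exploration. Its \textbf{tip} is the final current vertex, $|\alpha|$ is the number of edges crossed, and $\bar\alpha$ is the set of edges examined. We write $\alpha\le\gamma$ if $\alpha$ is an initial segment of $\gamma$. Each vertex is the tip of at most seven initial segments of a given trail.

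A \textbf{backbone} from $a$ to $b$ is a trail from $a$ that stops on first reaching $b$. By parity, every finite $F$ with $\partial F=\{a\}\triangle\{b\}$ determines such a backbone.

For a finite edge set $E=\{e_1,\dots,e_m\}$, with $e_k=y_kz_k$, put
\[
\zeta(E)=\lim_{\Lambda\uparrow\Z^3}\frac{Z_{\Lambda\setminus E}(\emptyset)}{Z_\Lambda(\emptyset)}
=\prod_{k=1}^m\Big(1+t\,G^{\{e_1,\dots,e_k\}}(y_k,z_k)\Big)^{-1}.
\]
The product formula and Property 1 show that
\begin{equation}\label{super}
\zeta(E\cup E')\ge\zeta(E)\zeta(E').
\end{equation}
The \textbf{weight} of a trail is $\rho(\alpha)=t^{|\alpha|}\zeta(\bar\alpha)$. It is translation invariant. A rotation of the lattice carries a trail to a trail of the same weight for the rotated ordering.

Sample $F\subset\Lambda$ with $\partial F=\{0\}\triangle\{x\}$, with probability proportional to $t^{|F|}$. As $\Lambda\uparrow\Z^3$, the probability that its backbone is $\gamma$ tends to $\rho(\gamma)/G(x)$. Thus
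\[
\P_N(\Gamma=\gamma)=\rho(\gamma)/\chi(N)
\]
for every backbone $\gamma$ from $0$ to a point of $\Lambda_N$. The events in our theorems involve only finitely many such $\gamma$.

\medskip
The first lemma is a form of the usual chain rule for backbones; see Aizenman, Barsky and Fern\'andez (1987).

\begin{lem}\label{chain}
Let $\alpha$ be a trail with tip $z$. The backbones $\gamma\ge\alpha$ that end at $b$ have total weight at most $\rho(\alpha)G(b-z)$.
\end{lem}

\begin{proof}
Work in a finite box $\Lambda$. If $F$ has such a backbone, then $F$ consists of the edges crossed by $\alpha$ and a subset of $\Lambda\setminus\bar\alpha$ with boundary $\{z\}\triangle\{b\}$. The total weight of these $F$, divided by $Z_\Lambda(\emptyset)$, tends to $\rho(\alpha)G^{\bar\alpha}(z,b)$. Now use Property 1.
\end{proof}

Call two trails \textbf{compatible} if neither examines an edge while standing at a vertex visited by the other. This holds if they have no common vertex. It also holds if they are backbones that meet only at a common tip. The two trails may use different orderings.

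\begin{lem}\label{join}
Let $\cP$ be a finite set of compatible pairs $(\alpha,\alpha')$, where $\alpha$ starts at $a$ and uses one fixed ordering, and $\alpha'$ starts at $b$ and uses another. Denote their tips by $z,z'$. Suppose that for any backbones $\Gamma$ from $a$ to $b$ and $\Gamma'$ from $b$ to $a$, in the respective orderings, at most $q$ pairs in $\cP$ satisfy $\alpha\le\Gamma$ and $\alpha'\le\Gamma'$. Then
\[
\sum_{(\alpha,\alpha')\in\cP}\rho(\alpha)\rho(\alpha')\,G^{\bar\alpha\cup\bar\alpha'}(z,z')\le q\,G(b-a).
\]
\end{lem}

\begin{proof}
By compatibility, an edge crossed by one trail is not examined by the other. In a large box $\Lambda$, form the sets $F$ consisting of the edges crossed by $\alpha$ or $\alpha'$, together with any subset of $\Lambda\setminus(\bar\alpha\cup\bar\alpha')$ with boundary $\{z\}\triangle\{z'\}$. Each has $\partial F=\{a\}\triangle\{b\}$. Their total weight divided by $Z_\Lambda(\emptyset)$ tends to
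\[
t^{|\alpha|+|\alpha'|}\,\zeta(\bar\alpha\cup\bar\alpha')\,G^{\bar\alpha\cup\bar\alpha'}(z,z'),
\]
which by \eqref{super} is at least the corresponding summand.

The trail $\alpha$ does not reach $b$ before its last stage, again by compatibility. So the backbone of $F$ from $a$ to $b$ begins with $\alpha$, and likewise the one from $b$ to $a$ begins with $\alpha'$. Each $F$ is therefore formed at most $q$ times.
\end{proof}

The last lemma attaches a connection to a given trail.

\begin{lem}\label{attach}
Let $H$ be a finite subgraph, let $v,b$ be vertices of $H$, and let $\gamma$ be a trail that visits $v$. Then
\[
G_H(v,b)\le2\sum_{\alpha}G(v-z)\,G_{H\setminus\bar\alpha}(z,b),
\]
where the sum is over the trails $\alpha\le\gamma$ whose tip $z$ lies in $H$.
\end{lem}

\begin{proof}
Let $e=zy$ be an edge of a finite graph $H'$, and let $\langle\cdot\rangle$ refer to $H'\setminus e$. By Property 2 and then Property 1,
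\begin{align*}
G_{H'}(v,b)-\langle\sigma_v\sigma_b\rangle
&=\frac{t\big(\langle\sigma_v\sigma_b\sigma_z\sigma_y\rangle-\langle\sigma_v\sigma_b\rangle\langle\sigma_z\sigma_y\rangle\big)}{1+t\langle\sigma_z\sigma_y\rangle}\\
&\le t\langle\sigma_v\sigma_z\rangle\langle\sigma_y\sigma_b\rangle+t\langle\sigma_v\sigma_y\rangle\langle\sigma_z\sigma_b\rangle
\ \le\ 2\,G(v-z)\,G_{H'}(z,b).
\end{align*}
Delete from $H$ the edges examined by $\gamma$, one at a time, until $\gamma$ first reaches $v$. At each deletion apply this inequality with $H'=H\setminus\bar\alpha$, where $\alpha$ is the current initial segment and $z$ is its tip. What remains at the end is $G_{H\setminus\bar\alpha}(v,b)$ for an $\alpha$ with tip $v$. This is covered by one more term of the sum, since $G(0)=1$.
\end{proof}

\section{Joining two backbones at a common endpoint}\label{sec:end}

Put $W(v)=\max_{|A|\le v}\sum_{z\in A}G(z)^2$. Property 3 gives
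\begin{equation}\label{W}
W(v)\le Cv^{1/3}.
\end{equation}
The next proof follows the first-intersection decompositions used for random walks (see Lawler 1991). The point here is that \eqref{W} holds for sets $A$ of any shape, so we need not know where the backbone tends to go.

\begin{prop}\label{first}
Let $\ell\ge1$ be an integer, and let $S$ be the total weight of the backbones from $0$ to $\Lambda_N$ with fewer than $\ell$ steps. Then
\[
S^2\le2\ell\,W(2\ell^2)\,\chi(2N)\le C\ell^{5/3}\chi(2N).
\]
\end{prop}

\begin{proof}
Translate these backbones so that they end at $0$. Sample two of them, $\gamma$ and $\gamma'$, independently and with probability proportional to weight. Let $p(z)$ be the probability that $\gamma$ visits $z$, and let $A=\{z:p(z)\ge1/(2\ell)\}$. Since $\sum_zp(z)\le\ell$, we have
\[
|A|\le2\ell^2\qquad\text{and}\qquad\sum_{z\notin A}p(z)^2\le\tfrac12 .
\]
So with probability at least $1/2$, every common vertex of $\gamma$ and $\gamma'$ lies in $A$.

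Let $z$ be the first vertex of $\gamma$ that lies on $\gamma'$. There is one, because both end at $0$. Stop the two backbones at their first visits to $z$. This gives backbones $\alpha,\alpha'$ that meet only at their common tip. By Lemma~\ref{chain},
\[
\tfrac12S^2\le\sum_{z\in A}G(z)^2\sum_{(\alpha,\alpha')}\rho(\alpha)\rho(\alpha'),
\]
where the inner sum is over the pairs with tip $z$ that arise in this way.

For fixed $z$, translate each pair so that $\alpha$ starts at $0$. This map is injective, and afterwards $\alpha'$ starts at some $w\in\Lambda_{2N}$. For each $w$, Lemma~\ref{join} applies with $q=\ell$. Indeed, given $\Gamma$ and $\Gamma'$, the number $|\alpha|<\ell$ determines $\alpha$, and then the common tip determines $\alpha'$. Hence the inner sum is at most $\ell\chi(2N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}]
Let $\kappa=\limsup_N\log\chi(N)/\log N$, so that $\kappa\le2$. By \eqref{chi}, for each $\lambda>0$,
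\[
G(x)\le C_\lambda(1+|x|)^{\kappa-3+\lambda}.
\]
Duminil-Copin and Panis (2025) proved that $\sum_xG(x)^2=\infty$. It follows that $\kappa\ge3/2$. For small $\lambda$ the last display therefore gives $W(v)\le C_\lambda v^{(2\kappa-3+2\lambda)/3}$.

We may assume $a>0$. Apply Proposition~\ref{first} with $\ell=\lfloor N^a\rfloor+1$, and use $\chi(2N)\le C\chi(N)$, to get
\[
\P_N(|\Gamma|\le N^a)^2\le C_\lambda\,N^{a(4\kappa-3+4\lambda)/3}/\chi(N).
\]
For infinitely many $N$ we have $\chi(N)\ge N^{\kappa-\lambda}$. Since $a<6/5\le3\kappa/(4\kappa-3)$, the resulting power of $N$ is negative when $\lambda$ is small.
\end{proof}

\section{The traveling salesman theorem and a tree of balls}\label{sec:flat}

For a finite set $Y\subset\R^3$ and a cube $Q$, let
\[
\beta_Y(Q)=(\diam Q)^{-1}\inf_{L}\ \sup_{y\in Y\cap Q}\dist(y,L),
\]
where the infimum is over lines. We need one half of the Traveling Salesman Theorem.

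\begin{thm}[Jones 1990; Okikiolu 1992 in $\R^d$]\label{tst}
If $Y\subset\R^3$ lies in a connected finite union of segments of total length $\mathcal L$, then
\[
\sum_Q\beta_Y(3Q)^2\diam Q\le C\mathcal L .
\]
The sum is over all dyadic cubes, and $3Q$ is the concentric cube with three times the side.
\end{thm}

\noindent\textbf{Notation:} Set $\delta=1/4000$. Let $\cE$ be a finite set of unit vectors such that every direction is within $1^\circ$ of one of them. Let $K$ be a large integer, chosen so that $K^\delta$ exceeds $50^2$, $|\cE|+1$, and an absolute constant arising in Lemma~\ref{count}. The number $\eps\in(0,\delta/3)$ will be fixed in Lemma~\ref{flat}. For large $n$, put
\[
\ell=\lfloor4n^{1+\eps}\rfloor,\qquad r=\lceil n^{1/7}\rceil,\qquad s_j=1000\,rK^j,
\]
and let $J$ be the largest integer with $s_J<n/2$. Note that $K^J\le n^{6/7}$.

\medskip
\noindent\textbf{Definitions:} A \textbf{short walk} is a nearest-neighbor walk with diameter at least $n$ and fewer than $\ell$ steps. We identify it with its set of vertices. A walk $\gamma$ is \textbf{flat} at $u$ on level $j$, in direction $e$, if $z-u$ makes an angle of at most $5^\circ$ with the line $\R e$ whenever
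\[
z\in\gamma\quad\text{and}\quad s_{j-1}/2\le|z-u|\le2s_j .
\]
A \textbf{profile} is a map $\tau:\{1,\dots,J\}\to\cE\cup\{*\}$ taking the value $*$ at most $\delta J$ times. A vertex $u\in\gamma$ \textbf{has profile} $\tau$ if $\gamma$ is flat at $u$ on level $j$, in direction $\tau(j)$, whenever $\tau(j)\ne*$. There are at most $n^\delta$ profiles.

\medskip
Bishop and Jones (1997) and Bishop, Jones, Pemantle and Peres (1997) used Theorem~\ref{tst} to count the offspring in a tree of nested pieces of a wiggly set. We adapt their method to show that a short walk has many flat points. Graczyk, Jones and Mihalache (2012) prove related results for continua that are wiggly at a positive density of scales.

\begin{lem}\label{flat}
If $\eps$ is small enough and $n$ is large, then every short walk contains at least $n^{1-\delta}/r$ vertices, at mutual distances at least $s_0$, each of which has some profile.
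\end{lem}

\begin{proof}
Let $\gamma$ be a short walk. Put $\Theta=100^{4/\delta}$. Let $h$ be a large integer, depending on $\Theta$ and $K$, and set
\[
M=K^h,\qquad I=\lfloor J/h\rfloor,\qquad R_i=s_{hi}=s_0M^i .
\]
We build a tree whose nodes are vertices of $\gamma$. The root is any vertex and has height $I$. The leaves have height $0$. A node $x$ of height $i\ge1$ will have children in $B(x,R_i)$ at mutual distances at least $4R_{i-1}$. All its descendants then lie in $B(x,\frac32R_i)$, so distinct leaves are at least $s_0$ apart.

Fix a node $x$ of height $i\ge1$, and write $d=R_{i-1}$. Let $Y$ be a maximal $4d$-separated subset of $\gamma\cap B(x,R_i)$. If $|Y|\ge\Theta M$, call $x$ \emph{heavy} and take $Y$ as its children. Otherwise call $x$ \emph{light}. We claim that a light node can be given at least $M/50$ children so that $\gamma$ is flat at each descendant leaf on all but $\delta h/4$ of the levels $j\in(h(i-1),hi]$.

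Let $Y'=Y\cap B(x,\frac34R_i)$. Join two points of $Y$ by a segment if they are within distance $9d$. This graph has bounded degree, so its total length is at most $C\Theta R_i$. The walk leaves $B(x,R_i)$, because $2R_i<n$. Following it outward from a point of $Y'$ shows that the component of that point has diameter at least $R_i/5$, and hence at least $M/45$ vertices. So at most $45\Theta$ components meet $Y'$. Joining each of these to $x$ by a segment and applying Theorem~\ref{tst}, we get
\begin{equation}\label{packing}
\sum_Q\beta_{Y'}(3Q)^2\diam Q\le C\Theta R_i .
\end{equation}

For $1\le k\le M/20$, choose $x_k\in\gamma$ with $5kd\le|x_k-x|<5kd+1$. These points are $4d$-separated. Consider the levels $j$ with $h(i-1)+2\le j\le hi-1$, for which $s_{j-1}\ge Kd$ and $s_j\le R_i/K$. Call $(k,j)$ \emph{bad} if no line passes within $s_{j-1}/200$ of all points of $Y'\cap B(x_k,3s_j)$.

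If $(k,j)$ is bad, the dyadic cube $Q$ containing $x_k$ with side in $[3s_j,6s_j)$ has $\beta_{Y'}(3Q)\ge c/K$. This cube determines $j$ and contains at most $Cs_j/d$ of the points $x_k$. By \eqref{packing}, there are at most $C\Theta K^2M$ bad pairs. Hence at least $M/50$ of the points $x_k$ are bad on at most $C_1\Theta K^2$ levels, where $C_1$ is absolute. These are the children of $x$. We choose $h$ so that $C_1\Theta K^2+2\le\delta h/4$.

Suppose that $(k,j)$ is not bad and that $u$ is a leaf descending from $x_k$ (or $x_k$ itself, if $i=1$). Every point of $\gamma\cap B(u,2s_j)$ is within $4d$ of a point of $Y'\cap B(x_k,3s_j)$. All such points, including $u$, are therefore within $s_{j-1}/100$ of one line. If $z$ is one of them and $|z-u|\ge s_{j-1}/2$, the angle between $z-u$ and this line has sine at most $1/25$. So $\gamma$ is flat at $u$ on level $j$ in some direction from $\cE$. This proves the claim.

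Now descend from the root by choosing children uniformly at random. A leaf with $H$ heavy ancestors is reached with probability at most $(50/M)^I\Theta^{-H}$. The open balls of radius $s_0/2$ about the leaves are disjoint, and each contains at least $s_0/2$ vertices of $\gamma$. Since $n\le2s_0M^{I+1}$, the number of leaves is at most
\[
2\ell/s_0\le16M^{I+1}n^\eps .
\]
Thus the probability that $H\ge\delta I/4$ is at most $16Mn^\eps2^{-I}$. For large $n$ we have $M^I\ge n^{1/2}$, so this probability tends to $0$ if we fix $\eps<1/(2\log_2M)$.

It follows that at least $\frac12(M/50)^I$ leaves have $H<\delta I/4$. This exceeds $n^{1-\delta}/r$ for large $n$, because $M^I\ge n/(2Ms_0)$ and $50^I\le n^{\delta/2}$. At each such leaf, the number of levels on which $\gamma$ is not flat is at most $\delta hI/4+\delta hI/4+h\le\delta J$.
\end{proof}

Next we choose the rotation that will make the corner. Given a profile $\tau$ and a rotation $\Phi$, call a finite set $Z\subset\R^3$ \textbf{aligned} if the following holds. Whenever $p,p'\in Z$ satisfy $s_{j-1}\le|p-p'|<s_j$ with $\tau(j)\ne*$, the vector $p-p'$ is within $10^\circ$ of both lines $\R\tau(j)$ and $\R\Phi\tau(j)$. Put
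\[
\Delta=n^{6/49+5\delta}.
\]

\begin{lem}\label{count}
For large $n$ and every profile $\tau$, there is a rotation $\Phi$ of $\Z^3$ such that every aligned set of diameter at most $\ell$ is covered by at most $\Delta$ sets of diameter less than $s_0$.
\end{lem}

\begin{proof}
Consider seven rotations: a quarter turn about each coordinate axis and a third of a turn about each main diagonal. If a unit vector $e$ makes angle $\varphi$ with the axis of one such $\Phi$, then
\[
-\tfrac12\le\langle e,\Phi e\rangle\le\cos^2\varphi .
\]
So $|\langle e,\Phi e\rangle|>4/5$ forces $\varphi<27^\circ$. Any two of the axes make an angle greater than $54^\circ$, so for a given $e$ this happens for at most one of the seven rotations. Choose $\Phi$ so that it happens for $e=\tau(j)$ on at most $J/7$ levels. On every other level with $\tau(j)\ne*$, the lines $\R\tau(j)$ and $\R\Phi\tau(j)$ make an angle greater than $36^\circ$. Call those levels \emph{transversal}.

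Let $N_j$ be the largest number of sets of diameter less than $s_0$ needed to cover an aligned set of diameter less than $s_j$, so that $N_0=1$. A maximal $s_{j-1}$-separated subset of such an aligned set has
\begin{itemize}
\item at most one point, if $j$ is transversal;
\item at most $2K$ points if $\tau(j)\ne*$, by projecting onto $\R\tau(j)$;
\item at most $CK^3$ points in every case.
\end{itemize}
A ball of radius $s_{j-1}$ is covered by $C$ sets of diameter less than $s_{j-1}$, and subsets of aligned sets are aligned. By induction and the choice of $K$,
\[
N_J\le C^JK^{J/7+3\delta J}\le n^{6/49+4\delta}.
\]
Finally, a set of diameter at most $\ell$ is covered by $CK^3n^{3\eps}\le n^\delta$ sets of diameter less than $s_J$.
\end{proof}

We will check alignment by the following observation. Suppose that $s_{j-1}\le|p-p'|<s_j$, and that a vector $y$ is within distance $20r$ of $\pm(p-p')$. Then $s_{j-1}/2\le|y|\le2s_j$, and the lines spanned by $y$ and $p-p'$ make an angle of at most $2^\circ$. Hence:
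\begin{equation}\label{obs}
\parbox{0.85\textwidth}{If such a $y$ has the form $z-u$, where $z$ lies on a walk that is flat at $u$ on level $j$ in direction $e$, then $p-p'$ is within $10^\circ$ of $\R e$.}
\end{equation}

\section{Joining two backbones at a corner}\label{sec:corner}

We keep the notation of Section~\ref{sec:flat}.

\begin{prop}\label{second}
Let $S$ be the total weight of the backbones from $0$ that are short walks. For large $n$,
\[
S^2\le n^{-1.73}\,\chi(3\ell)^3 .
\]
\end{prop}

\begin{proof}
\textbf{1. Marked points.} Let $\gamma$ be one of these backbones. The balls of radius $100r$ about the points given by Lemma~\ref{flat} are disjoint. At most $\ell/(n^{2\delta}r)$ of them contain more than $n^{2\delta}r$ vertices of $\gamma$. Discard their centers and apply the pigeonhole principle to the profiles of the remaining points. We obtain an $s_0$-separated set $U(\gamma)\subset\gamma$ of exactly $\lceil n^{1-3\delta}/r\rceil$ points that share a profile and satisfy
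\begin{equation}\label{mass}
|\gamma\cap B(u,100r)|\le n^{2\delta}r\qquad\text{for all }u\in U(\gamma).
\end{equation}

For each $u\in U(\gamma)$ choose vertices $v_1,\dots,v_r$ of $\gamma$ with $\|v_k-u\|_\infty=k$. Let $V(\gamma)$ be the set of all these vertices, so that $|V(\gamma)|\ge n^{1-3\delta}$. A ball $B(z,3r)$ contains such vertices for at most one $u$, and $|v_k-z|\ge\big|k-\|z-u\|_\infty\big|$. By Property 3,
\begin{equation}\label{log}
\sum_{v\in V(\gamma)\cap B(z,3r)}G(v-z)\le C\log n\qquad\text{for every }z\in\Z^3.
\end{equation}

Some profile $\tau$ is shared by a family $\cS$ of these backbones with total weight $S_1\ge n^{-\delta}S$. Take $\Phi$ from Lemma~\ref{count} and let $\cS'=\Phi\cS$. This is a family of backbones for the rotated ordering, also of total weight $S_1$. We carry the sets $U$ and $V$ along with all rotations and translations. Thus each $\gamma'\in\cS'$ is flat at the points of $U(\gamma')$ in the directions $\Phi\tau(j)$.

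\medskip
\noindent\textbf{2. Disjoint placements.} Fix $\gamma\in\cS$ and $\gamma'\in\cS'$. A \emph{placement} is a triple $(w,v,v')$ with
\[
w\in\Z^3,\qquad v\in V(\gamma),\qquad v'\in V(\gamma'+w),\qquad\|v'-v\|_1\le r .
\]
There are at least $n^{2-6\delta}r^3$ placements.

We claim that at most $\Delta r^2$ of them use any given $w$. Each placement comes from points $u\in U(\gamma)$ and $u'\in U(\gamma'+w)$ with $|u-u'|\le5r$. Let $Z$ be the set of $u$ that have such a partner $u'$; the partner is unique. Apply \eqref{obs} to the difference of two points of $Z$ and to the difference of their partners. This shows that $Z$ is aligned. It is also $s_0$-separated, so $|Z|\le\Delta$ by Lemma~\ref{count}. Each point of $Z$ accounts for at most $r^2$ placements, which proves the claim.

At most $\ell^2$ values of $w$ make $\gamma'+w$ meet $\gamma$. The fraction of placements using these values is at most
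\[
\frac{\ell^2\Delta r^2}{n^{2-6\delta}r^3}\le16\,n^{2\eps+11\delta-1/49},
\]
which tends to $0$. So $\gamma$ and $\gamma'+w$ are disjoint for at least $\frac12n^{2-6\delta}r^3$ placements.

\medskip
\noindent\textbf{3. Connecting the two trails.} Take a disjoint placement and let $Q=v+\Lambda_r$. Start from \eqref{connector}. Apply Lemma~\ref{attach} to $\gamma$ at $v$ in the graph $Q$, and then to $\gamma'+w$ at $v'$ in each graph $Q\setminus\bar\alpha$. With Property 1 this gives
\begin{equation}\label{twosided}
c\,r^{-2}\le G_Q(v,v')\le4\sum_{\alpha,\alpha'}G(v-z)\,G(v'-z')\,G^{\bar\alpha\cup\bar\alpha'}(z,z').
\end{equation}
The sum is over $\alpha\le\gamma$ and $\alpha'\le\gamma'+w$ whose tips $z,z'$ lie in $Q$. In particular $|v-z|\le3r$ and $|v'-z'|\le3r$.

Let $\cP_w$ be the set of all pairs $(\alpha,\alpha')$ that occur in \eqref{twosided} for a given $w$, as $\gamma,\gamma',v,v'$ vary. It is empty unless $w\in\Lambda_{3\ell}$. Every pair in $\cP_w$ has the following properties.
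\begin{enumerate}
\item[(a)] $\alpha$ and $\alpha'$ have no common vertex, and $|z-z'|\le4r$.
\item[(b)] $\alpha\le\gamma$ for some $\gamma\in\cS$ such that $z$ is within $5r$ of a point of $U(\gamma)$.
\item[(c)] $\alpha'\le\gamma''$ for some $\gamma''\in\cS'+w$ such that $z'$ is within $5r$ of a point of $U(\gamma'')$.
\end{enumerate}

Multiply \eqref{twosided} by $\rho(\gamma)\rho(\gamma')$, and sum over $\gamma$, $\gamma'$ and the disjoint placements. On the right, fix $w$ and $(\alpha,\alpha')$. The sums over $v$ and $v'$ are bounded by \eqref{log}. By Lemma~\ref{chain}, the backbones in $\cS$ that extend $\alpha$ have total weight at most $\rho(\alpha)\chi(\ell)$, and the same bound holds for $\alpha'$. Therefore
\begin{equation}\label{summed}
S_1^2\,n^{2-6\delta}r\le C(\log n)^2\chi(\ell)^2\sum_{w\in\Lambda_{3\ell}}\ \sum_{(\alpha,\alpha')\in\cP_w}\rho(\alpha)\rho(\alpha')\,G^{\bar\alpha\cup\bar\alpha'}(z,z').
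\end{equation}

\medskip
\noindent\textbf{4. Locating the corner.} Fix $w$, a backbone $\Gamma$ from $0$ to $w$, and a backbone $\Gamma'$ from $w$ to $0$ for the rotated ordering. We count the pairs in $\cP_w$ with $\alpha\le\Gamma$ and $\alpha'\le\Gamma'$. Let $Z$ be the set of their tips $z$. All of these lie on the longest $\alpha$, so $\diam Z\le\ell$.

The set $Z$ is aligned. To see this, take two of the pairs, $(\alpha_1,\alpha_1')$ and $(\alpha_2,\alpha_2')$, with $s_{j-1}\le|z_1-z_2|<s_j$ and $\tau(j)\ne*$. One of $\alpha_1,\alpha_2$ extends the other, say $\alpha_1\le\alpha_2$. Then $z_1$ lies on the backbone $\gamma$ that (b) provides for $\alpha_2$, and some $u\in U(\gamma)$ is within $5r$ of $z_2$. By \eqref{obs} with $y=z_1-u$, the vector $z_1-z_2$ is within $10^\circ$ of $\R\tau(j)$. Likewise one of $\alpha_1',\alpha_2'$ extends the other. The same argument, using (a) and (c), gives a vector $y$ within $13r$ of $\pm(z_1-z_2)$. It shows that $z_1-z_2$ is within $10^\circ$ of $\R\Phi\tau(j)$.

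By Lemma~\ref{count}, $Z$ is covered by $C\Delta$ sets of diameter at most $r$. Consider the pairs whose tip $z$ lies in one of these sets, and apply (b) to the longest $\alpha$ among them. All their tips $z$ lie in $\gamma\cap B(u,6r)$ for a single $\gamma\in\cS$ and a single $u\in U(\gamma)$. By \eqref{mass}, there are at most $7n^{2\delta}r$ choices for $\alpha$. The corresponding tips $z'$ are within $9r$ of one another, so in the same way there are at most $7n^{2\delta}r$ choices for $\alpha'$.

Thus Lemma~\ref{join} applies to $\cP_w$ with $q=C\Delta n^{4\delta}r^2$. The double sum in \eqref{summed} is then at most $q\,\chi(3\ell)$. Since $S\le n^\delta S_1$, we conclude that
\[
S^2\le C(\log n)^2\,n^{-2+12\delta}\,\Delta\,r\,\chi(3\ell)^3\le C(\log n)^2\,n^{-2+13/49+17\delta}\,\chi(3\ell)^3 .
\]
The proposition follows because $13/49+17\delta<0.27$.
\end{proof}

\section{The length of the backbone: Proof of Theorem~\ref{main}}\label{sec:proof}

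Let $\eps$ be as in Section~\ref{sec:flat}. Let $S(n)$ be the total weight of the backbones from $0$ whose endpoint $x$ satisfies $n\le|x|<2n$ and which have at most $|x|^{1+\eps}$ steps. For large $n$ these are short walks ending in $\Lambda_{2n}$, so Propositions~\ref{first} and~\ref{second} both apply. Multiplying the two bounds and using \eqref{chi} gives
\[
S(n)^4\le C\ell^{5/3}\chi(4n)\cdot n^{-1.73}\chi(3\ell)^3\le C\,n^{5/3-1.73+11\eps}\,\chi(n)^4 .
\]
The exponent is less than $-0.06$. After adjusting $C$ to cover small $n$, we have
\begin{equation}\label{scale}
S(n)\le C\,n^{-1/70}\chi(n)\qquad\text{for all }n\ge1 .
\end{equation}

By \eqref{chi}, $\P_N(|X|<2N^{1/3})\le CN^{2/3}/\chi(N)\le CN^{-1/3}$. The remaining values of $|X|$ are covered by the intervals $[n,2n)$, where $n$ is a power of $2$ with $N^{1/3}\le n\le2N$. For these $n$ we have $\chi(n)\le C\chi(N)$. Summing \eqref{scale} over them yields
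\[
\P_N\big(|\Gamma|\le|X|^{1+\eps}\big)\le CN^{-1/3}+\sum_n\frac{S(n)}{\chi(N)}\le CN^{-1/210}.
\]
This proves the theorem. \qed

\section{Concluding remarks}\label{sec:remarks}

If the exponent $\eta$ exists, the proof of Theorem~\ref{explicit} applies with $\kappa=2-\eta$ at all large $N$. It then gives every exponent below $(6-3\eta)/(5-4\eta)$. At the predicted value $\eta\approx0.036$ this is about $1.21$, still far from the predicted dimension.

Several related questions remain open. Our estimates average over the endpoint, and we have not proved them for each fixed distant $x$. They count lattice steps and lose small powers of $n$, so they do not bound the Hausdorff dimension of a scaling limit. They also concern the backbone, rather than the shortest path in $F$ or in the critical random-cluster model. Lemma~\ref{join} works because two compatible explorations can be recovered from the joined configuration. Joining two shortest paths may create a shortcut, and then this recovery fails.

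\section*{References}
\begingroup
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

Aizenman, M. (1982). Geometric analysis of $\varphi^4$ fields and Ising models, I and II. \emph{Comm. Math. Phys.} \textbf{86}, 1--48.

Aizenman, M., Barsky, D. J. and Fern\'andez, R. (1987). The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} \textbf{47}, 343--374.

Aizenman, M. and Burchard, A. (1999). H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} \textbf{99}, 419--453.

Aizenman, M. and Graham, R. (1983). On the renormalized coupling constant and the susceptibility in $\varphi^4_4$ field theory and the Ising model in four dimensions. \emph{Nuclear Phys. B} \textbf{225}, 261--288.

Beffara, V. (2008). The dimension of the SLE curves. \emph{Ann. Probab.} \textbf{36}, 1421--1452.

Bishop, C. J. and Jones, P. W. (1997). Wiggly sets and limit sets. \emph{Ark. Mat.} \textbf{35}, 201--224.

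Bishop, C. J., Jones, P. W., Pemantle, R. and Peres, Y. (1997). The dimension of the Brownian frontier is greater than 1. \emph{J. Funct. Anal.} \textbf{143}, 309--336.

Chelkak, D., Duminil-Copin, H., Hongler, C., Kemppainen, A. and Smirnov, S. (2014). Convergence of Ising interfaces to Schramm's SLE curves. \emph{C. R. Math. Acad. Sci. Paris} \textbf{352}, 157--161.

Duminil-Copin, H. and Hammond, A. (2013). Self-avoiding walk is sub-ballistic. \emph{Comm. Math. Phys.} \textbf{324}, 401--423.

Duminil-Copin, H. and Panis, R. (2025). New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. \emph{Comm. Math. Phys.} \textbf{406}; arXiv:2404.05700.

Fr\"ohlich, J., Simon, B. and Spencer, T. (1976). Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} \textbf{50}, 79--95.

Graczyk, J., Jones, P. W. and Mihalache, N. (2012). Metric properties of mean wiggly continua. arXiv:1203.6501.

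Griffiths, R. B. (1967). Correlations in Ising ferromagnets, I and II. \emph{J. Math. Phys.} \textbf{8}, 478--489.

Jones, P. W. (1990). Rectifiable sets and the traveling salesman problem. \emph{Invent. Math.} \textbf{102}, 1--15.

Lawler, G. F. (1991). \emph{Intersections of Random Walks}. Birkh\"auser, Boston.

Lebowitz, J. L. (1974). GHS and other inequalities. \emph{Comm. Math. Phys.} \textbf{35}, 87--92.

Lieb, E. H. (1980). A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.} \textbf{77}, 127--135.

Madras, N. (1995). A rigorous bound on the critical exponent for the number of lattice trees, animals, and polygons. \emph{J. Stat. Phys.} \textbf{78}, 681--699.

Messager, A. and Miracle-Sol\'e, S. (1977). Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} \textbf{17}, 245--262.

Okikiolu, K. (1992). Characterization of subsets of rectifiable curves in $\R^n$. \emph{J. London Math. Soc.} (2) \textbf{46}, 336--348.

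Shimada, H. and Hikami, S. (2016). Fractal dimensions of self-avoiding walks and Ising high-temperature graphs in 3D conformal bootstrap. \emph{J. Stat. Phys.} \textbf{165}, 1006--1035.

Simon, B. (1980). Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} \textbf{77}, 111--126.

Winter, F., Janke, W. and Schakel, A. M. J. (2008). Geometric properties of the three-dimensional Ising and XY models. \emph{Phys. Rev. E} \textbf{77}, 061108.

\endgroup
\end{document}
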